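\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{cons}[thm]{Construction}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Kgeo}{K_0^{\mathrm{geo}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
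\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\coker}{coker}

\title{Frobenius semisimplicity under the Tate conjecture,\\ and the purity of $p$-adic monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Weil--Deligne representations that the $p$-adic local monodromy theorem attaches to a variety are expected to be Frobenius semisimple and pure. We study how much of this follows from the Tate conjecture over finite fields, taken only as the surjectivity of the cycle class maps. Assuming it at every prime, we show that the unipotent part of any Frobenius element of a Zariski dense $G$-local system on a curve, with $G$ simply connected, comes from a homomorphism $\PGL_2\to G$. We deduce a parity law for the Jordan blocks of Frobenius on every smooth projective variety. Under the same assumption, the semisimplicity conjecture becomes equivalent to a statement modulo $2$ about the Grothendieck group of motives, and that statement implies the $\ell$-adic and $p$-adic weight-monodromy conjectures. The proof uses the semidefinite Hodge--Riemann inequality for algebraic classes, which we derive unconditionally from the hard Lefschetz theorem.
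\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$, a finite extension $K$ of $\QQ_p$, and a smooth proper variety $X$ over $K$. For every prime $\lambda$, the space $H^i(X_{\overline K},\QQ_\lambda)$ gives rise to a Weil--Deligne representation. For $\lambda\neq p$ this is Grothendieck's monodromy theorem. For $\lambda=p$ it follows, by the work of Berger \cite{Ber}, from the $p$-adic local monodromy theorem of Andr\'e \cite{And}, Kedlaya \cite{Ked} and Mebkhout \cite{Meb}. With representations valued in a reductive group in mind, Ye \cite{Ye} extended the latter theorem to $G$-$(\varphi,\nabla)$-modules.

These theorems produce a Frobenius and a nilpotent operator $N$. Two further properties are expected when the representation comes from geometry.
\begin{itemize}
\item \emph{Semisimplicity}: the Frobenius is diagonalizable. For good reduction this is a case of the conjecture of Grothendieck and Serre on varieties over finite fields.
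\item \emph{Purity}, or the weight-monodromy conjecture: the $j$-th graded piece of the monodromy filtration of $N$ has Frobenius weight $i+j$.
\end{itemize}
Purity is known, for example, for surfaces \cite{RZ,Mok} and for complete intersections in toric varieties \cite{Sch,BKV}. Both properties were recently proved for hyper-K\"ahler varieties \cite{IZ}. M.~Saito \cite{Sai} showed that purity for $\lambda\ne p$ follows from the standard conjectures over finite fields, including the equality of homological and numerical equivalence.

One may ask whether both properties follow from the Tate conjecture alone. In characteristic $0$, Moonen \cite{Moo} proved that the Tate conjecture implies semisimplicity of the global Galois action. In characteristic $p$, the corresponding result there assumes in addition that homological and numerical equivalence agree. Given the Tate conjecture, this assumption is equivalent to semisimplicity.

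Let $k=\overline\FF_p$, and let $K_0$ be the Grothendieck group of numerical motives over $k$ with rational coefficients. Let $\Kgeo\subseteq K_0$ be the subgroup generated by the motives $h^i(X)(r)$, for $X$ smooth projective, and by the Tate twists of direct summands of motives of abelian varieties. How far the classes of varieties are from exhausting $K_0$ is a question that goes back to Grothendieck \cite[letter of 16 August 1964]{GS}. Here is the main result.

\begin{thm}[Theorems~\ref{T:parity} and~\ref{T:main}]\label{T':main}
Assume the Tate conjecture over finite fields of characteristic $p$, at every prime including $p$ (Hypothesis~\ref{H:Tate}).
\begin{itemize}
\item[(i)] On each $\ell$-adic or crystalline cohomology group of each smooth projective variety over $k$, all Jordan blocks of Frobenius have odd size, and the number of blocks of size $\equiv\pm3\pmod 8$ is even.
\item[(ii)] Frobenius is semisimple on all these groups if and only if $K_0/\Kgeo$ is $2$-divisible.
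\item[(iii)] If $K_0/\Kgeo$ is $2$-divisible, then the Weil--Deligne representations of every smooth proper variety over $K$ are Frobenius semisimple and pure, for every $\lambda$.
\end{itemize}
\end{thm}

The condition in (ii) says nothing about Frobenius, and it puts no restriction on the motives $h^i(X)$ themselves. It holds, for instance, if every motive has an odd multiple that is a virtual sum of twisted cohomology groups of varieties. Part (i) does not need this condition. It implies that, over a large finite field, the order of a pole of the zeta function either equals the rank of the corresponding group of numerical cycles or exceeds it by at least $6$ (Corollary~\ref{C:pole}).

The parity law in (i) has a group-theoretic source.

\begin{thm}[Theorem~\ref{T:G}]\label{T':G}
Assume Hypothesis~\ref{H:Tate}. Let $U$ be a smooth curve over a finite field of characteristic $p$, let $G$ be a simply connected semisimple group over $\Ql$, and let $\rho\colon\pi_1(U)\to G(\Ql)$ be continuous with Zariski dense image. At every point of the compactification of $U$, the unipotent part of Frobenius lies in the image of a homomorphism $\PGL_2\to G$.
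\end{thm}

For $G=\SL_2$ or $\Sp_4$ every such homomorphism is trivial, so the conclusion is semisimplicity. Both theorems need a sign at the real place. It is supplied by the following inequality, for which we give a complete proof.

\begin{thm}[Theorem~\ref{T:HR}]\label{T':HR}
Let $X$ be a smooth projective variety of dimension $2d$ over an algebraically closed field, and let $H$ be an ample class. If $z\in H^{2d}(X,\QQ_\ell(d))$ is the class of an algebraic cycle with rational coefficients and $zH=0$, then $(-1)^d\int_Xz^2\geq0$.
\end{thm}

This is a semidefinite form of Grothendieck's standard conjecture of Hodge type. That conjecture is classical for divisors, was proved for abelian fourfolds by Ancona \cite{Anc}, and is obtained for all abelian varieties in \cite{OAI}.

Of the three theorems, only Theorem~\ref{T':HR} is unconditional. We do not prove the weight-monodromy conjecture. We have also not been able to deduce the condition on $K_0$ from the Tate conjecture, so it remains open whether the Tate conjecture alone implies semisimplicity.

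The proofs go as follows. For Theorem~\ref{T':HR}, we apply the hard Lefschetz theorem to blown-up projective bundles over powers of a variety, and find that certain operators have real eigenvalues. A primitive class of the wrong sign would produce a non-real one. The idea of applying hard Lefschetz on a projective bundle to obtain positivity is due to Bloch and Gieseker \cite{BG}; see also \cite{RT}.

Under the Tate conjecture, a Jordan block of even size would give a simple algebra over $\QQ$ that is split at all finite places and, by Theorem~\ref{T':HR}, not at infinity. This is impossible. The argument is in the spirit of Serre's example of a supersingular elliptic curve, and of the uses of Hilbert reciprocity in \cite{Anc,Pal}.

Lafforgue's theorem \cite{Laf} carries the absence of even blocks over to local systems, which gives Theorem~\ref{T':G}. We then lift the monodromy of vanishing cohomology to a spin group, as in the Kuga--Satake construction and in \cite{Pat}. A degeneration passes from vanishing cohomology to the cohomology of an arbitrary variety.

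Section~\ref{S:pre} fixes notation and records the results that we quote. Section~\ref{S:HR} proves Theorem~\ref{T':HR} and can be read on its own. Section~\ref{S:blocks} studies Jordan blocks, and its last subsection completes the proof of Theorem~\ref{T':main}.

\section{Preliminaries}\label{S:pre}

\subsection{Notation and conventions}

The letter $\lambda$ denotes any prime, and $\ell$ a prime different from the characteristic. For $X$ smooth projective over $k=\overline\FF_p$, we write $H^*_\ell(X)$ for \'etale cohomology with coefficients in $\QQ_\ell$, and $H^*_p(X)$ for crystalline cohomology with coefficients in $W(k)[1/p]$. Cycles and correspondences have rational coefficients.

A model of $X$ over $\FF_q$ has a Frobenius endomorphism $F$, which acts linearly on each $H^*_\lambda(X)$. Jordan blocks are taken over an algebraic closure of the coefficient field. Their sizes do not change when $F$ is replaced by a power, so we enlarge $\FF_q$ freely.

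The following hypothesis is in force in Section~\ref{S:blocks}, and only there. See \cite{Tate,Mil2} for background.

\begin{hyp}\label{H:Tate}
For every smooth projective $X$ defined over a finite field $\FF_q\subset k$, every $r$ and every prime $\lambda$, the kernel of $F-q^r$ on $H^{2r}_\lambda(X)$ is spanned by classes of algebraic cycles.
\end{hyp}

\subsection{Jordan blocks}

\begin{defn}
Let $V$ be a finite-dimensional vector space in characteristic $0$ with an automorphism $F$. We call $V$ \emph{odd} if all Jordan blocks of $F$ have odd size. We let $\delta(V)\in\ZZ/2$ be the number of blocks of size $\equiv\pm3\pmod8$.
\end{defn}

By the Jacobson--Morozov theorem, the unipotent part of $F$ comes from an action of $\SL_2$, and the blocks correspond to the irreducible summands. Thus $V$ is odd if and only if $-1\in\SL_2$ acts trivially.

\begin{lem}\label{L:Jordan}
\begin{itemize}
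\item[(i)] If $V\neq0$ and $V\otimes V'$ are odd, then $V'$ is odd.
\item[(ii)] If $F$ preserves a nondegenerate alternating form up to a scalar, then $\delta(V)=0$.
\item[(iii)] Suppose that $V$ is a quadratic space and that the action of $\SL_2$ comes from $\theta\colon\SL_2\to\Spin(V)$ with $\theta(-1)=1$. Then $\delta(V)=0$.
\end{itemize}
\end{lem}
\begin{proof}
Part (i) follows from the action of $-1$. For (ii), the blocks of a given odd size of a unipotent symplectic matrix are even in number. In (iii), $V$ is odd. A block of size $2m+1$ has positive weights $2,4,\dots,2m$. Hence the highest weight of $\SL_2$ on the spin representation is the sum of $m(m+1)/2$ over all blocks. This weight is even, and $m(m+1)/2$ is odd exactly when $2m+1\equiv\pm3\pmod 8$.
\end{proof}

\subsection{Motives and local systems over finite fields}\label{S:quoted}

The weak and hard Lefschetz theorems hold for each $H_\lambda^*$. The characteristic polynomial of a correspondence of degree $0$ on $H^i_\lambda(X)$ has rational coefficients and is independent of $\lambda$. The K\"unneth projectors are given by polynomials in $F$ that do not depend on $\lambda$. For these facts see \cite{WeilII,KM,GM}. It follows that numerically trivial endomorphisms of homological motives are nilpotent \cite{Jan}. Consequently, $\ell$-adic homological motives and numerical motives over $k$ have the same isomorphism classes.

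Let $U$ be a smooth curve over $\FF_q$ with smooth compactification $C$, let $\cW$ be a lisse $\Ql$-sheaf on $U$, and let $x\in C$ be a closed point. We write $\psi_x\cW$ for the representation of the decomposition group at $x$, equipped with a Frobenius element. The conjugacy class of the unipotent part of this element does not depend on its choice, and the sizes of its blocks are unchanged by finite covers of $C$ \cite[\S8]{Del73}. So we may always assume that inertia acts unipotently. We then write $N$ for the logarithm of the monodromy.

\begin{thm}[Lafforgue]\label{T:Laf}
Let $\cW$ be an irreducible lisse $\Ql$-sheaf on $U$ whose determinant has finite order. Then a Tate twist of its generic fibre is a subquotient of the cohomology of a variety over $\FF_q(U)$.
\end{thm}

This is proved in \cite{Laf}. We use the formulation of \cite[\S1.3]{Dri}.

\begin{lem}[{\cite[Theorem 2.15 and Proposition 2.17]{Dri}}]\label{L:curve}
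Let $\cV$ be a lisse $\ell$-adic sheaf on a dense open subset of a smooth connected variety $\Pi$ over $\FF_q$. Given a closed point of $\Pi$ and a tangent line there, there is a morphism from a smooth curve to $\Pi$, passing through that point with that tangent line, such that $\cV$ and its pullback have the same arithmetic monodromy group.
\end{lem}

\section{The Hodge--Riemann inequality}\label{S:HR}

In this section the base is any algebraically closed field. We write $H^*$ for $\ell$-adic cohomology and trivialize the Tate twist.

\subsection{Realizable polynomials}

\begin{defn}\label{D:real}
A matrix $B(t)\in\Mat_b(\QQ[t])$ is \emph{realizable} if there are
\begin{itemize}
\item a smooth projective connected variety $Y$ of dimension $2a+m$, with $a,m\ge0$,
\item ample classes $\omega_0,\omega_1\in\Pic(Y)\otimes\QQ$,
\item $\QQ_\ell$-linearly independent families $v_1,\dots,v_b\in H^{2a}(Y)$ and $v'_1,\dots,v'_b\in H^{2a+2m}(Y)$,
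\end{itemize}
such that, for all $t\in\QQ$, the class $\omega_t=(1-t)\omega_0+t\omega_1$ satisfies
\[\omega_t^m v_j=\sum_iB_{ij}(t)v_i',\qquad \omega_t^{m+1}v_j=0 .\]
\end{defn}

The second equation says that every monomial of degree $m+1$ in $\omega_0,\omega_1$ kills the $v_j$.

\begin{lem}\label{L:basic}
Let $B$ and $B_1$ be realizable. Then $B(t)$ is invertible for all $t\in[0,1]\cap\QQ$. Moreover, $B\otimes B_1$ is realizable, and so is $B(\alpha+\beta t)$ whenever $\alpha,\alpha+\beta\in[0,1]\cap\QQ$.
\end{lem}
\begin{proof}
The first assertion is the hard Lefschetz theorem. For the second, take the product of the two varieties and the sum of the classes, and absorb a binomial coefficient in the $v_i'$. For the third, use $\omega_\alpha$ and $\omega_{\alpha+\beta}$.
\end{proof}

A \emph{weight function} is a function on $[0,1]$ of the form
\[g(t)=c-\sum_ic_i(\varepsilon_i-t)_+,\qquad g(0)>0,\]
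where the sum is finite, $c,c_i,\varepsilon_i$ are rational, $c_i\geq0$, $0<\varepsilon_i<1$, and $x_+=\max(x,0)$. Weight functions are stable under rational convex combinations. Integrals of functions are over $[0,1]$.

\begin{propo}\label{P:integrate}
If $B$ is realizable and $g$ is a weight function, then $\int gB+t\int B$ is realizable. In particular, $\int gB$ is invertible.
\end{propo}
\begin{proof}
Choose an integer $M>0$ such that $Mg=c-\sum_i(\varepsilon_i-t)_+$, allowing repetitions among the $\varepsilon_i$. After scaling, $\omega_0$ and $\omega_1$ are the classes of line bundles $L_0$ and $L_1$. Put $D=\omega_1-\omega_0$.

Let $P=\PP(L_0\oplus L_1)$, with tautological class $\xi$ and with sections $\sigma_0,\sigma_1$ such that $\xi|_{\sigma_j}=\omega_j$. Put $\zeta=\xi-\omega_0$, so that $[\sigma_0]=\zeta-D$. Choose distinct points $p_i\in\PP^1$, and let $Z$ be the blow-up of $P\times\PP^1$ along the subvarieties $\sigma_0\times\{p_i\}$. Let $E_i$ be the exceptional divisors, and let $\eta$ be the pullback of the class of a point of $\PP^1$. For rational $c'\geq c$, put
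\[\Omega=\xi+c'\eta-\sum_i\varepsilon_iE_i .\]

\emph{Step 1: $\Omega$ is ample.} Scaling $L_1$ gives an action of $\GG_m$ on $Z$. The fixed components are the strict transforms of $\sigma_0\times\PP^1$ and $\sigma_1\times\PP^1$, and one further copy of $Y$ in each $E_i$. The restrictions of $\Omega$ to them are
\[\omega_0+\Big(c'-\sum_i\varepsilon_i\Big)\eta,\qquad\omega_1+c'\eta,\qquad\omega_{\varepsilon_i},\]
and these are ample. The closures of the one-dimensional orbits lie in finitely many numerical classes, on which $\Omega$ has degree $1$, $\varepsilon_i$ or $1-\varepsilon_i$. Every curve degenerates under $\GG_m$ to an effective sum of invariant curves. So $\Omega$ and all nearby classes are nef, and $\Omega$ is ample by Kleiman's criterion.

\emph{Step 2: the powers of $\Omega$.} We have
\[\zeta^2=D\zeta,\qquad\eta^2=\zeta E_i=\eta E_i=0,\qquad E_iE_j=0\quad(i\neq j).\]
The strict transforms of $\sigma_0\times\PP^1$ and $P\times\{p_i\}$ are disjoint, so $(\zeta-D-E_i)(\eta-E_i)=0$. Hence
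\[E_i^2=-\zeta\eta+D(\eta-E_i),\qquad E_i^3=-DE_i^2 .\]
Taylor's formula now gives $\xi^j=\omega_0^j+j\zeta\int\omega_t^{j-1}dt$ and
\[\Omega^j=\xi^j+jc'\eta\,\xi^{j-1}+\sum_i\Big(-j\varepsilon_i\omega_0^{j-1}E_i+j(j-1)E_i^2\int(\varepsilon_i-t)_+\,\omega_t^{j-2}dt\Big).\]
Let $v$ be one of $v_1,\dots,v_b$. Since $v$ is killed by the monomials of degree $m+1$ in $\omega_0$ and $D$, we obtain $\Omega^{m+3}v=0$ and
\[\Omega^{m+2}v=(m+2)(m+1)\,\zeta\eta\int\big(Mg(t)+c'-c\big)\,\omega_t^mv\,dt .\]
The classes $\zeta\eta\, v_i'$ are independent, because they push forward to the $v_i'$. Taking $c'=c$ and $c'=c+M$ as the two endpoints proves the proposition.
\end{proof}

\subsection{Reality of eigenvalues}

Put $g_0(t)=2-(1-t)^2$.

\begin{lem}\label{L:convex}
Let $\phi$ be a continuous map from $[0,1]$ to a finite-dimensional real vector space, whose values span that space. Then $\int g_0\phi$ is an interior point of the convex hull of finitely many vectors $\int g\phi$, with $g$ a weight function.
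\end{lem}
\begin{proof}
It suffices to show that $\int g_0\phi$ is interior to the convex hull of all the $\int g\phi$. If not, there is a nonzero linear form $\mu$ with $\int g\,\mu(\phi)\geq\int g_0\,\mu(\phi)$ for all $g$. If $h$ is smooth, compactly supported in $(0,1)$ and $C^2$-small, then
\[g_0(t)\pm h(t)=2-\int(\varepsilon-t)_+\big(2\mp h''(\varepsilon)\big)\,d\varepsilon\]
is a uniform limit of weight functions. So $\int h\,\mu(\phi)=0$ for all such $h$. Thus $\mu(\phi)=0$, a contradiction.
\end{proof}

Let $E$ be a number field, and put $E_\RR=E\otimes\RR$. Call $f\in E[t]$ \emph{realizable} if $B(t)v=f(t)v'$ for some realizable matrix $B$ and some nonzero constant vectors $v,v'$ over $E$. Such an $f$ has no rational zero in $[0,1]$. Realizable elements of $E[t]$ are stable under products, nonzero scalars, the substitutions of Lemma~\ref{L:basic}, and the operation $f\mapsto\int gf+t\int f$. In particular,
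\[\Sigma_E=\{f'(\tfrac12)/f(\tfrac12)\mid f\in E[t]\text{ realizable}\}\]
is a $\QQ$-subspace of $E$. We make two observations.
\begin{itemize}
\item[(a)] For $s\in\Sigma_E$, the map $\exp(s(t-\frac12))\colon[0,1]\to E_\RR$ is a uniform limit of realizable polynomials. Indeed, normalize the corresponding $f$ by $f(\frac12)=1$ and take $f\big(\frac12+\frac1n(t-\frac12)\big)^n$.
\item[(b)] For $f\in E[t]$, every element of $E$ in the convex hull of the vectors $\int gf$ is itself of the form $\int gf$. Indeed, these vectors lie in $E$, so the convex combination can be chosen rational.
\end{itemize}

\begin{lem}\label{L:field}
If $\Sigma_E$ generates the field $E$, then $E$ has a real place.
\end{lem}
\begin{proof}
We first show that $\Sigma_E=E$. Since $E$ has finitely many subfields, $\Sigma_E$ contains a primitive element $s$. The values of $\exp(s(t-\frac12))$ span $E_\RR$. By (a), so do the values of some realizable $f$. By Lemma~\ref{L:convex} and (b), the numbers $\gamma=\int gf/\int f$ include all elements of $E$ in some nonempty open subset of $E_\RR$. Each $t+\gamma$ is realizable, so $(\gamma+\frac12)^{-1}\in\Sigma_E$. These elements span $E$ over $\QQ$.

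Now suppose that $E_\RR\cong\CC^r$. The entire function $s\mapsto\int g_0(t)e^{st}dt$ has exponential type, is positive on $\RR$, and tends to $0$ in both directions along the imaginary axis. By Hadamard's factorization theorem it has infinitely many zeros, and these come in non-real conjugate pairs. Let $s^*\in\CC^r$ have as its coordinates $r$ distinct zeros in the upper half plane, and put $\phi(t)=\exp(s^*(t-\frac12))$. The values of $\phi$ span $E_\RR$ over $\RR$, and $\int g_0\phi=0$.

By Lemma~\ref{L:convex}, the origin is interior to the convex hull of finitely many $\int g\phi$. This remains true for every map uniformly close to $\phi$. Since $\Sigma_E=E$ is dense in $E_\RR$, observation (a) shows that it is true for some realizable $f$. By (b), $\int gf=0$ for some weight function $g$. This contradicts Proposition~\ref{P:integrate}.
\end{proof}

\begin{propo}\label{P:reality}
If $B$ is realizable, then all eigenvalues of $B(0)^{-1}B'(0)$ are real.
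\end{propo}
\begin{proof}
Fix a nonconstant weight function $g$. Let $\gamma_j$ be the eigenvalues of $\Gamma(B)=(\int B)^{-1}\int gB$, and let $E$ be the field they generate. Each $t+\gamma_j\in E[t]$ is realizable by Proposition~\ref{P:integrate}, so $\Sigma_E$ generates $E$. As $E$ is Galois over $\QQ$, Lemma~\ref{L:field} shows that all $\gamma_j$ are real.

Apply this to $B(\beta t)$ for small rational $\beta>0$. We have
\[\Gamma(B(\beta t))=\int g+\beta\Big(\int tg-\frac12\int g\Big)B(0)^{-1}B'(0)+O(\beta^2).\]
The factor in parentheses is positive, because $g$ is nondecreasing and nonconstant. Subtract $\int g$, divide by $\beta$, and let $\beta\to0$.
\end{proof}

\begin{cons}\label{C:w}
Let $R=\bigoplus_{i=0}^nR^i$ be a finite-dimensional graded $\QQ$-vector space. Let $\omega$ be an operator of degree $1$ such that the maps $\omega^{n-2i}\colon R^i\to R^{n-i}$ are bijective. Then $R$ is a representation of $\SL_2$, and the Weyl element acts by an operator $w$ that sends $R^i$ to $R^{n-i}$. If $x\in R^i$ is primitive and $m=n-2i$, then
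\begin{equation}\label{E:w}
w\Big(\frac{\omega^jx}{j!}\Big)=(-1)^j\frac{\omega^{m-j}x}{(m-j)!}.
\end{equation}
The operator $w$ is compatible with tensor products, and it is a regular function of $\omega$ on the open set where it is defined.
\end{cons}

\begin{cor}\label{C:reality}
Let $Y$ be smooth, projective and connected of dimension $n$, with ample classes $\omega_0,\omega_1$. Let $R^i\subseteq H^{2i}(Y)$ be $\QQ$-subspaces such that $R^i\otimes\QQ_\ell\to H^{2i}(Y)$ is injective, $\dim R^i=\dim R^{n-i}$, and $R=\bigoplus R^i$ is stable under $\omega_0$ and $\omega_1$. Let $w_t$ be the operator attached to $\omega_t$. Then for $d\leq n/2$, the eigenvalues of $w_0^{-1}\frac{dw_t}{dt}\big|_{t=0}$ on $R^d$ are real.
\end{cor}
\begin{proof}
Construction~\ref{C:w} applies by the hard Lefschetz theorem. Assume $R^d\neq0$, put $b=\dim R^{<d}$, and consider $\bigwedge^{b+1}R\subseteq H^*(Y^{b+1})$. Its pieces of lowest and highest degree are
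\[V=\textstyle\bigwedge^bR^{<d}\otimes R^d,\qquad V'=\bigwedge^bR^{>n-d}\otimes R^{n-d}.\]
Their degrees add up to $\dim Y^{b+1}$. Let $m$ be the difference of these degrees. On $Y^{b+1}$ we use the sum of the pullbacks of $\omega_t$. Its $(m+1)$-th power kills $V$, so its $m$-th power is a realizable matrix $B(t)\colon V\to V'$. By \eqref{E:w}, $B(t)$ is the restriction of $m!\bigwedge^{b+1}w_t$. So it is the product of $w_t|_{R^d}$ and a scalar in $\QQ(t)$ that is regular and nonzero at $0$. Now apply Proposition~\ref{P:reality}.
\end{proof}

\subsection{Primitive algebraic classes}

\begin{thm}\label{T:HR}
Let $X$ be smooth projective of dimension $2d$, and let $H$ be an ample class. If $z\in H^{2d}(X)$ is the class of an algebraic cycle and $zH=0$, then $(-1)^d\int_Xz^2\geq0$.
\end{thm}
\begin{proof}
We may assume that $X$ is connected, $d\geq1$, and $z^2=cH^{2d}$ with $c\in\QQ^\times$. We must show that $(-1)^dc>0$. The classes $1,H,\dots,H^{2d},z$ are independent over $\QQ_\ell$, and their $\QQ$-span is an algebra $A$.

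\emph{Step 1: a projective bundle.} A positive multiple of $z$ is the Chern character of a difference $[\cE_1]-[\cE_2]$ of vector bundles. Choose an exact sequence
\[0\to\cE_3\to (L^{-1})^{\oplus r}\to\cE_2\to0\]
with $c_1(L)$ a multiple of $H$ and $r>2d$. Put $\cE=(\cE_1\oplus\cE_3)\otimes L$. Since $zH=0$, the class $\ch(\cE)-r$ is a positive multiple of $z$. After rescaling $z$, we have $\sum(-1)^ic_i(\cE)=\exp(-z)$.

For a parameter $\epsilon$, put
\[R_\epsilon=A[\xi]\big/\big(\xi^r-\epsilon z\xi^{r-d}+\tfrac12\epsilon^2z^2\xi^{r-2d}\big),\]
and let $\deg$ be the coefficient of $H^{2d}\xi^{r-1}$ in top degree. Then $R_1$ is a subalgebra of $H^*(\PP(\cE))$ to which Corollary~\ref{C:reality} applies. The class $\xi+sH$ is ample for large rational $s$.

\emph{Step 2: a matrix with real eigenvalues.} The space $R_\epsilon^d$ has the basis $H^i\xi^{d-i}$ ($0\leq i\leq d$), $z$. Let $w$ be the operator attached to $\omega=\xi+H$ on $R_\epsilon$, and let $S(\epsilon)$ be the Gram matrix of $\deg(x\cdot wy)$ in this basis. It is symmetric, and it is a rational function of $\epsilon$ that is regular at $0$. Let $\Theta$ be the diagonal matrix with entry $i$ at $H^i\xi^{d-i}$ and entry $d$ at $z$.

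For $\epsilon=s^{-d}$, the substitution $H\mapsto sH$, $z\mapsto s^dz$ is an isomorphism $R_\epsilon\to R_1$ that takes $\xi+H$ to $\xi+sH$. So the corresponding Gram matrix for $(R_1,\xi+sH)$ is
\[s^{2d}\,s^{-\Theta}S(s^{-d})\,s^{-\Theta}.\]
We shall see that $S(0)$ is invertible. Take the logarithmic derivative in $s$ and apply Corollary~\ref{C:reality}. We find that
\[T(\epsilon)=S^{-1}\big(\Theta S+S\Theta+d\,\epsilon\, S'\big)\]
has only real eigenvalues, for a sequence of positive $\epsilon$ tending to $0$.

\emph{Step 3: first order in $\epsilon$.} Write $S=S_0+\epsilon S_1+O(\epsilon^2)$. We have $R_0=A\otimes\QQ[\xi]/(\xi^r)$, and $w$ is the tensor product of the operators of the two factors. By \eqref{E:w}, $S_0$ is diagonal and invertible, and
\[S_0(H^d,H^d)=\frac{(-1)^d}{(r-1)!},\qquad S_0(z,z)=\frac c{(r-1)!}.\]
The substitution $z\mapsto-z$ identifies $R_\epsilon$ with $R_{-\epsilon}$, so the diagonal entries of $S_1$ vanish.

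We claim that $S_1(z,H^d)\neq0$. Write $wH^d=\omega^{r-1}y_\epsilon$ with $y_\epsilon\in R^d_\epsilon$. By \eqref{E:w}, $y_\epsilon\equiv H^d/(r-1)!$ modulo $\omega R_\epsilon^{d-1}$. So $y_\epsilon$ is a homogeneous polynomial $y_\epsilon(H,\xi)$ that does not involve $z$. Since $zH=0$,
\[S(\epsilon)(z,H^d)=y_\epsilon(0,1)\deg(z\xi^{r-1+d})=\epsilon c\,y_\epsilon(0,1).\]
Suppose that $y_0(0,1)=0$. Then $y_0=Hy$ with $y\neq0$ of degree $d-1$. In $R_0$, the element $\omega^{r-1}y_0=wH^d$ is a multiple of $H^d\xi^{r-1}$. Therefore $\omega^{r-1}y=0$ in $\QQ[H,\xi]/(H^{2d},\xi^{r-1})$. This contradicts the hard Lefschetz theorem for $\PP^{2d-1}\times\PP^{r-2}$, which has dimension $2(d-1)+(r-1)$. The claim follows.

Finally,
\[T(\epsilon)=2\Theta+\epsilon\,S_0^{-1}(\Theta S_1-S_1\Theta+dS_1)+O(\epsilon^2).\]
The eigenspace of $2\Theta$ for the eigenvalue $2d$ is spanned by $H^d$ and $z$. The corresponding $2\times2$ block of the first order term is that of $dS_0^{-1}S_1$. By first order perturbation theory, $T(\epsilon)$ has eigenvalues $2d\pm d\mu\epsilon+o(\epsilon)$, where
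\[\mu^2=\frac{S_1(z,H^d)^2}{S_0(H^d,H^d)\,S_0(z,z)}\neq0 .\]
By Step 2, $\mu$ is real. Hence $(-1)^dc>0$.
\end{proof}

\section{Jordan blocks of Frobenius}\label{S:blocks}

From now on we assume Hypothesis~\ref{H:Tate}.

\subsection{Motives with a single block}

\begin{cons}\label{C:A}
Let $X$ be smooth projective over $k$. Let $\pi$ be a correspondence that induces, for every $\lambda$, a projector from $H^*_\lambda(X)(r)$ onto a subspace of $H_\lambda^{2r}(X)(r)$ on which $F$ is unipotent. For $\lambda\neq p$, let $V_\lambda$ be this subspace. For $\lambda=p$ the subspace is an isocrystal of slope $0$ over $k$, and we let $V_p$ be its canonical $\QQ_p$-structure, the space fixed by the semilinear Frobenius.

Let $\cA\subseteq\prod_\lambda\End(V_\lambda)$ be the $\QQ$-algebra formed by the $\pi\gamma\pi$, where $\gamma$ runs through the correspondences of degree $0$. The trace $\tau(a)=\tr(a\mid V_\lambda)$ is rational and independent of $\lambda$. Let $\overline\cA$ be the quotient of $\cA$ by the kernel of the form $\tau(ab)$.
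\end{cons}

\begin{lem}\label{L:split}
The number $n_m$ of Jordan blocks of size $m$ on $V_\lambda$ is independent of $\lambda$. We have $\overline\cA\cong\prod_m\Mat_{n_m}(\QQ)$, and $\tau$ is $m$ times the matrix trace on the factor of index $m$.
\end{lem}
\begin{proof}
Let $C_\lambda$ be the commutant of $F$ in $\End(V_\lambda)$. An element of $\cA$ commutes with a power of the unipotent operator $F$, and hence with $F$. By Hypothesis~\ref{H:Tate} for $X\times X$, the map $\cA\otimes\QQ_\lambda\to C_\lambda$ is onto. The kernel of the trace form of $C_\lambda$ is its Jacobson radical. Thus
\[\overline\cA\otimes\QQ_\lambda\cong C_\lambda/\mathrm{rad}(C_\lambda)\cong\prod_m\Mat_{n_m(\lambda)}(\QQ_\lambda),\]
and $\tau$ is $m$ times the matrix trace on the factor of index $m$.

So $\overline\cA$ is semisimple. Its centre splits at every prime, and is therefore a product of copies of $\QQ$. Each simple factor is split at all finite places, so it is split by the reciprocity law for the Brauer group of $\QQ$. The numbers $m$ and $n_m(\lambda)$ can now be read off from $(\overline\cA,\tau)$.
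\end{proof}

\begin{propo}\label{P:odd}
Suppose that $F$ has a Jordan block of size $m$ on some $H^i_\lambda(X)$. Then $m$ is odd. Moreover, there is a motive over $k$ with rational coefficients on whose $\ell$-adic realization $F$ has a single Jordan block, of size $m$.
\end{propo}
\begin{proof}
We may assume $m\geq2$, so that $i\geq1$. Let $\alpha$ be the eigenvalue of the block. By Honda--Tate theory, $q^i/\alpha$ is a Frobenius eigenvalue on $H^1$ of an abelian variety $B$ over $\FF_{q^i}$, and Frobenius is semisimple on the powers of $B$. Replacing $X$ by $X\times B^i$ and $q$ by $q^i$, we may assume that the block lies in $H_\lambda^{2r}(X)$ and has eigenvalue $q^r$.

By the Lefschetz decomposition for an ample class $H$, we may assume that the block lies in the primitive part. Restriction to a smooth complete intersection of dimension $2r$ is split injective on $H^{2r}_\lambda$ and preserves primitivity. So we may also assume that $\dim X=n=2r$.

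Let $\pi$ be the orthogonal projector onto the part of the primitive cohomology of $H^n_\lambda(X)(r)$ on which $F$ is unipotent. We check that it is induced by one correspondence for all $\lambda$. By Hypothesis~\ref{H:Tate} and Zariski density, some correspondence $\theta$ induces an isomorphism $H_\ell^{n+2}\to H_\ell^{n-2}$ for one prime $\ell$. The characteristic polynomial of $\theta H^2$ on $H_\lambda^{n-2}$ is independent of $\lambda$. By the Cayley--Hamilton theorem, one correspondence $\theta'$ therefore inverts $H^2\colon H_\lambda^{n-2}\to H_\lambda^{n+2}$ for all $\lambda$. Then $\pi$ is the product of $1-H\theta'H$ and a rational polynomial in $F$.

Apply Construction~\ref{C:A} to $\pi$. Transposition of correspondences is an involution $\dagger$ of $\cA$, which acts on $V_\ell$ as the adjoint for the symmetric cup product pairing. The class $z_a$ of $a\in\cA$ lies in $V_\ell\otimes V_\ell$, so it is a primitive class in the middle degree of $X\times X$. As $n$ is even, Theorem~\ref{T:HR} gives
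\[\tau(aa^\dagger)=\int_{X\times X} z_a^2\geq0 .\]
The form $\tau(ab^\dagger)$ is nondegenerate on $\overline\cA$, so it is positive definite there.

Take $a$ of rank one in the factor $\Mat_{n_m}(\QQ)$ of Lemma~\ref{L:split}. Then $aa^\dagger$ lies in the same factor, has rank one, and has nonzero trace. So a multiple of it is a self-adjoint idempotent of rank one. The kernel of $\cA\to\overline\cA$ is a nil ideal. Hence a suitable polynomial in a self-adjoint preimage of this idempotent is a self-adjoint idempotent $e\in\cA$. The motive $(X,e,r)$ has realization $eV_\ell$, which is a single block of size $m$.

The cup product is nondegenerate on $eV_\ell$, and $u=\log F$ is skew-adjoint. The bilinear form $(x,u^{m-1}y)$ on $eV_\ell$ has rank one and is $(-1)^{m-1}$-symmetric. An alternating form has even rank, so $m$ is odd.
\end{proof}

\subsection{$G$-local systems}

We use the notation of \S\ref{S:quoted}. Call a lisse sheaf on $U$ \emph{geometric} if, on a dense open subset, it is a direct summand of $R^if_*\Ql$ for some smooth projective morphism $f$.

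\begin{lem}\label{L:geometric}
If $\cH$ is geometric, then $\psi_x\cH$ is odd for every closed point $x\in C$.
\end{lem}
\begin{proof}
We may assume that $x$ is rational and that inertia acts unipotently. Let $i$ be the weight of $\cH$, and let $P_m$ be the part of $\ker N$ of weight $i-m$. By \cite[1.8.4]{WeilII}, $\psi_x\cH$ is a direct sum of twists of the $P_m$. Moreover, the natural map
\[\nu\colon\ker N\longrightarrow\coker N\]
identifies $P_0$ with the part of $\coker N$ of weight $i$.

We first show that $P_0$ is odd. By de Jong's theorem \cite{dJ}, after shrinking $U$, the sheaf $\cH$ is a direct summand of $R^if_*\Ql|_U$ for a morphism $f\colon Z\to C$ with $Z$ smooth and projective. Let $j\colon U\to C$ be the inclusion. By the relative hard Lefschetz theorem and the decomposition by supports \cite[5.4.10, 5.3.11]{BBD}, the complex $j_*\cH[-i]$ is a direct summand of $Rf_*\Ql$ over $\FF_q$.

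Cup product with the class of $x$ is a natural transformation $x^*\to x^!(1)[2]$. On $j_*\cH$ it induces $\pm\nu$. On $Rf_*\Ql$ it induces the map $H^i(Z_x)\to H^{i+2}_{Z_x}(Z)(1)$ given by the class of the divisor $f^*x$. By the projection formula, the latter factors through $H^i(\widetilde Z)$, where $\widetilde Z$ is a disjoint union of smooth projective alterations of the components of $Z_x$. Hence $\nu$ factors through $H^i(\widetilde Z)$, compatibly with Frobenius. So $P_0$ is a direct summand of $H^i(\widetilde Z)$, and it is odd by Proposition~\ref{P:odd}.

Now let $\cE$ be the first cohomology sheaf of an elliptic curve over $\FF_q(U)$ with multiplicative reduction at $x$. Frobenius is semisimple on $\psi_x\cE$. The sheaf $\cH\otimes\Sym^m\cE$ is geometric, and by the Clebsch--Gordan formula its space $P_0$ is a twist of the space $P_m$ of $\cH$. So every $P_m$ is odd.
\end{proof}

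\begin{thm}\label{T:G}
Let $G$ be a connected, simply connected semisimple group over $\Ql$, and let $\rho\colon\pi_1(U)\to G(\Ql)$ be continuous with Zariski dense image. Let $x\in C$ be a closed point, and let $\theta\colon\SL_2\to G$ be a Jacobson--Morozov homomorphism for the unipotent part of Frobenius at $x$. Then $\theta(-1)=1$.
\end{thm}
\begin{proof}
The geometric monodromy group is normal in $G$ with commutative quotient, so it equals $G$. This remains true after any finite cover. Let $\cW$ be the sheaf attached to an irreducible representation of $G$. It suffices to show that $\psi_x\cW$ is odd.

By \cite{dJ}, after a finite extension of the base field, the cohomology of a variety is an iterated extension of subquotients of twisted cohomology groups of smooth projective varieties. So Theorem~\ref{T:Laf} shows that, after a finite cover, $\cW$ is geometrically a constituent of a geometric sheaf $\cH$. The sheaf $\cH$ is geometrically semisimple \cite[3.4.1]{WeilII}. Its $\cW$-isotypic part is therefore a direct summand of the form $\cW\otimes A$, where $A\neq0$ is a vector space with a Frobenius. By Lemma~\ref{L:geometric}, $\psi_y\cW\otimes A$ is odd for every $y$.

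The regular semisimple elements form a dense open subset of $G$. By Chebotarev's theorem, there is thus a point $y$ at which Frobenius is semisimple on $\cW$. Lemma~\ref{L:Jordan}(i), applied at $y$, shows that $A$ is odd. Applied at $x$, it then shows that $\psi_x\cW$ is odd.
\end{proof}

\begin{cor}\label{C:spin}
Let $\cV$ be a lisse sheaf on $U$ with a nondegenerate symmetric pairing $\cV\otimes\cV\to\Ql$. Suppose that the identity component $G$ of its arithmetic monodromy group is semisimple. Then $\delta(\psi_x\cV)=0$ for all closed points $x\in C$.
\end{cor}
\begin{proof}
Let $\widetilde G\to G$ be the simply connected cover. Over a finite extension of $\QQ_\ell$, it induces an isomorphism between suitable compact open subgroups. So, after a finite \'etale cover of $U$, the monodromy representation lifts to $\widetilde G$, with Zariski dense image. The homomorphism $\widetilde G\to\SO(\psi_x\cV)$ lifts to the spin group. Now combine Theorem~\ref{T:G} with Lemma~\ref{L:Jordan}(iii).
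\end{proof}

\subsection{The parity law}

Let $M$ be a smooth connected variety of dimension $n+1$, with $n$ even, embedded as a closed subvariety of a projective space. Let $\Pi$ be the dual projective space. Over the open subset of $\Pi$ that parametrizes smooth hyperplane sections, their $n$-th cohomology is the orthogonal direct sum of the geometrically constant sheaf $H^n(M)$ and the sheaf $\cV$ of vanishing cohomology.

\begin{lem}\label{L:van}
Given a closed point $x\in\Pi$ and a tangent line at $x$, there is a smooth curve mapping to $\Pi$, passing through $x$ with that tangent line, on which $\delta(\psi_x\cV)=0$.
\end{lem}
\begin{proof}
We may assume $\cV\neq0$. This sheaf is geometrically semisimple, and it has no geometric invariants, by the invariant cycle theorem. The Radon transform is an equivalence on perverse sheaves modulo constant ones \cite{Bry}, \cite[Chapter IV]{KW}. So $\cV$ is geometrically irreducible. The sheaf $\cV(n/2)$ is orthogonal, so its determinant has finite order. By \cite[1.3.9--1.3.12]{WeilII}, the identity component of its arithmetic monodromy group is semisimple. Apply Lemma~\ref{L:curve} and Corollary~\ref{C:spin}.
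\end{proof}

\begin{thm}\label{T:parity}
For every smooth projective $X$ over $k$, every $i$ and every $\lambda$, the space $H^i_\lambda(X)$ is odd and $\delta(H^i_\lambda(X))=0$.
\end{thm}
\begin{proof}
The first assertion is Proposition~\ref{P:odd}. For odd $i$, the second follows from Lemma~\ref{L:Jordan}(ii) and the hard Lefschetz theorem. Let $i$ be even. After enlarging $\FF_q$, the blocks with eigenvalue different from $q^{i/2}$ come in dual pairs. So $\delta(H_\lambda^i(X))$ is independent of $\lambda$ by Lemma~\ref{L:split}. We take $\lambda=\ell$, omit it from the notation, and argue by induction on $n=\dim X$. We may assume that $X$ is connected and $n\geq1$.

\emph{Step 1: $i\neq n$.} By the hard Lefschetz theorem we may assume $i<n$. Let $Y$ be a smooth hyperplane section. If $i\leq n-2$, then $H^i(X)\cong H^i(Y)$. If $i=n-1$, then $H^i(Y)$ is the direct sum of $H^i(X)$ and a stalk of the vanishing cohomology, and $\delta$ vanishes on that stalk by Lemma~\ref{L:van}. In both cases the induction hypothesis gives the result.

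\emph{Step 2: a degeneration.} Let $i=n$. Put $M=X\times\PP^1$ and $\mathcal L=L\boxtimes\cO(1)$, with $L$ very ample. Choose general sections $s_1,s_2$ of $\mathcal L$ and $s_0$ of $\mathcal L^2$. For $j=1,2$, the divisor $D_j=\{s_j=0\}$ is the blow-up of $X$ along a smooth subvariety of codimension $2$.

Apply Lemma~\ref{L:van} to the embedding of $M$ given by $\mathcal L^2$, the point $x=[s_1s_2]$, and the direction of $s_0$. In a local parameter $t$ on the resulting curve, the family of hyperplane sections has the equation
\[s_1s_2+t\big(s_0+O(t)\big)=0 .\]
Let $\psi$ be the limit at $x$ of its $n$-th cohomology. Then
\[\psi\cong H^n(X)\oplus H^{n-2}(X)(-1)\oplus\psi_x\cV .\]
By Step 1 and Lemma~\ref{L:van}, we have $\delta(\psi)=\delta(H^n(X))$.

\emph{Step 3: computing $\delta(\psi)$.} Near $t=0$, the total space is singular only along $s_0=s_1=s_2=t=0$, where it has transversal ordinary double points. Blowing up the Weil divisor $D_1$ gives a projective strictly semistable model. Its special fibre is $D_1'\cup D_2$, where $D'_1$ is the blow-up of $D_1$ along a smooth subvariety. The two components meet in $S\cong D_1\cap D_2$.

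The weight filtration of $\psi$ has graded pieces of weights $n-1$, $n$ and $n+1$, and it splits compatibly with Frobenius. The outer pieces are dual to each other, so their contributions to $\delta$ cancel. By the weight spectral sequence \cite{RZ}, the middle piece is the cohomology of the complex
\[H^{n-2}(S)(-1)\longrightarrow H^n(D_1')\oplus H^n(D_2)\longrightarrow H^n(S).\]
The divisor $S$ is ample on $D_2$. Hence the composite $H^{n-2}(S)(-1)\to H^n(D_2)\to H^n(S)$ is bijective. So the first arrow is split injective, the second is split surjective, and the two outer terms are isomorphic, all compatibly with Frobenius. It follows that
\[\delta(\psi)=\delta(H^n(D_1'))+\delta(H^n(D_2)).\]
By the blow-up formula and the induction hypothesis, each term on the right equals $\delta(H^n(X))$. Thus $\delta(\psi)=0$, and Step 2 gives $\delta(H^n(X))=0$.
\end{proof}

\begin{cor}\label{C:pole}
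Let $X$ be smooth projective over a sufficiently large $\FF_q$, and let $r\geq0$. The order of the pole of $\zeta(X,s)$ at $s=r$, minus the rank of the group of codimension $r$ cycles modulo numerical equivalence, is either $0$ or at least $6$.
\end{cor}
\begin{proof}
By Hypothesis~\ref{H:Tate} and Poincar\'e duality, the rank is the number of blocks of size $1$ with eigenvalue $q^r$. So the difference is the total size of the larger blocks with that eigenvalue. By Theorem~\ref{T:parity}, their sizes are odd, and a block of size $3$ or $5$ cannot occur alone.
\end{proof}

\subsection{Semisimplicity and purity}

\begin{thm}\label{T:main}
The following are equivalent.
\begin{itemize}
\item[(i)] Frobenius is semisimple on $H^*_\lambda(X)$ for every smooth projective $X$ over $k$ and every $\lambda$.
\item[(ii)] The group $K_0/\Kgeo$ is $2$-divisible.
\end{itemize}
If they hold, then for every smooth proper variety $X$ over a finite extension $K$ of $\QQ_p$, and for all $i$ and $\lambda$, the Weil--Deligne representation of $H^i(X_{\overline K},\QQ_\lambda)$ is Frobenius semisimple and pure of weight $i$.
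\end{thm}
\begin{proof}
If (i) holds, then every simple numerical motive over $k$ is a Tate twist of a direct summand of the motive of an abelian variety \cite[Remark 2.7]{Mil}. So $K_0=\Kgeo$.

Suppose that (ii) holds. By \S\ref{S:quoted}, applying $\delta$ to $\ell$-adic realizations defines a homomorphism $\delta\colon K_0\to\ZZ/2$. It vanishes on $\Kgeo$, by Theorem~\ref{T:parity} and the semisimplicity of Frobenius on abelian varieties. By (ii), it is zero. Now suppose that $F$ has a block of size at least $2$ on some $H^i_\lambda(X)$. The tensor square of this block contains a block of size $3$, which is then a block of $H^{2i}_\lambda(X\times X)$. Proposition~\ref{P:odd} gives a motive whose realization is a single block of size $3$. On this motive $\delta=1$, a contradiction. So (i) holds.

Assume (i). The intersection pairing between Tate classes of complementary degrees is then perfect. So homological and numerical equivalence agree over $k$, for every $\lambda$. The Lefschetz standard conjecture follows from Hypothesis~\ref{H:Tate}, by the Cayley--Hamilton argument in the proof of Proposition~\ref{P:odd}. Hence the Hodge--Riemann form on primitive algebraic classes is nondegenerate. It is semidefinite by Theorem~\ref{T:HR}, applied to complete intersections. Thus all the standard conjectures hold over $k$.

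Let $X$ be smooth and proper over $K$. Semisimplicity and purity pass to direct summands, and can be checked after a finite extension of $K$. By \cite{dJ}, we may therefore assume that $X$ has a projective strictly semistable model. For $\lambda=p$, the representation is then given by Hyodo--Kato cohomology \cite{Tsu}. For each $\lambda$ there is a weight spectral sequence, which degenerates at $E_2$ \cite{RZ,Mok,Nak}. The graded pieces of its abutment in degree $i$ have distinct weights, and are subquotients of sums of twisted cohomology groups of the strata. So Frobenius is semisimple by (i).

Purity for $\lambda\neq p$ follows from the standard conjectures by \cite[Theorem 0.4]{Sai}. Finally, the pages $E_1$ for the various $\lambda$, with their differentials and the operator $N$, are the realizations of one complex of motives, formed from the strata by restriction and Gysin maps. The category of motives over $k$ is now semisimple abelian \cite{Jan}, and every realization is exact and faithful. So the bijectivity of $N^j$ between the terms of $E_2$ of weights $i+j$ and $i-j$ does not depend on $\lambda$. This gives purity for $\lambda=p$.
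\end{proof}

\end{document}
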